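\documentclass[a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\divi}{div}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mgbar}{\overline{M}_g}
\newcommand{\rgl}{\mathcal{R}_{g,\ell}}

\title[Curves with level structure]{Almost all moduli spaces of curves with level structure are of general type}
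\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10, 14E08, 14K25}
\keywords{level curves, Kodaira dimension, moduli, theta functions, Dehn twists}

\begin{document}

\begin{abstract}
We prove that only finitely many moduli spaces of curves of genus $g\ge2$ with an abelian level structure fail to be of general type. For curves with a point of order $\ell$ in the Jacobian we give explicit bounds in every genus $g\ge4$; when $g\ge5$, any prime $\ell\ge2^{g+1}-1$ suffices. We also show that for $g\ge4$ every non-trivial Galois \'etale cover of the moduli stack of curves is of general type.
\end{abstract}

\maketitle

\section{Introduction}

The modular curves $X_1(\ell)$ are rational for small $\ell$, but have genus at least two as soon as $\ell\ge16$. More generally, only finitely many congruence subgroups of $\mathrm{SL}_2(\Zz)$ give a modular curve of a given genus~\cite{Tho}. Borisov~\cite{Bor} found the same behavior in genus two: only finitely many subgroups of finite index in $\Sp_4(\Zz)$ give a threefold which is not of general type. In higher genus, the analogous objects are the moduli spaces of curves with an abelian level structure. They include the spaces of Prym curves, the components of the spaces of spin curves, and the spaces $\rgl$ of curves with a point of order $\ell$ in the Jacobian.

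The moduli space $M_g$ itself is of general type for $g\ge24$~\cite{HM,EH}, and by more recent work for $g\ge19$~\cite{FJP,Far26}. The question therefore concerns smaller genera, where it has been studied one level structure at a time. The Kodaira dimensions of the spaces of spin curves are known~\cite{Far10,FV}. Prym curves are treated in~\cite{FL,Far26}, and $\mathcal{R}_{g,3}$ is of general type for $g\ge12$~\cite{CEFS}. At the opposite end, Brunebarbe~\cite{Bru} proves strong hyperbolicity properties for \emph{full} level structures of large prime level. Two obstacles have stood in the way of the remaining cases. First, $\rgl\to M_g$ is unramified along part of the boundary however large $\ell$ is, and in small genus the known effective divisors do not vanish enough there. Second, Chiodo and Farkas~\cite{CF} showed that for $\ell=5$ and $\ell>6$ the compactification of $\rgl$ has new non-canonical singularities, and they left open whether pluricanonical forms extend over them. To our knowledge, for primes $\ell\ge5$ and $g\ge3$, the space $\rgl$ was known to be of general type only when $M_g$ is.

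Here we prove the analogue of the finiteness theorems above for curves of all genera. We do not settle the extension problem of~\cite{CF}. Instead, we produce pluricanonical forms whose boundary zeros are large enough to force them to extend.

\subsection{Idea of the proof and main results}

We work over $\Cc$. For a subgroup $\Pi$ of finite index in the mapping class group $\Mod_g$, let $M_g(\Pi)$ be the quotient of Teichm\"uller space by $\Pi$. If $\Pi$ is the preimage of a subgroup $\Gamma\subset\Sp_{2g}(\Zz)$, we write $M_g(\Gamma)$ and speak of an \emph{abelian level structure}. For instance, $\rgl$ is obtained from the stabilizer of an element of order $\ell$ in $(\Zz/\ell)^{2g}$. A variety is of general type if a smooth projective model of it is.

\begin{theorem}\label{thm:finite}
There are only finitely many pairs $(g,\Gamma)$, with $g\ge2$ and $\Gamma\subset\Sp_{2g}(\Zz)$ of finite index, such that $M_g(\Gamma)$ is not of general type. In particular, $\rgl$ is of general type for all but finitely many pairs $(g,\ell)$ with $g\ge2$.
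\end{theorem}

The canonical class of the stack of stable curves is $13\lambda-2\delta$. On a cover, the coefficient $2$ drops to at most $\frac32$ along every ramified component of the boundary. For $g\ge4$ there are effective divisors of slope at most $\frac{17}2$, and $\frac32\cdot\frac{17}2<13$. These divisors therefore take care of the ramified components, and we will see that they also take care of all singularities. It remains to find a modular form of small weight which vanishes on the unramified components over the divisor $\Delta_0$ of irreducible nodal curves. If there are few such components, a dimension count provides one.

For $\gamma\in\Mod_g$, let $\fix(\gamma,\Pi)$ be the proportion of the cosets in $\Mod_g/\Pi$ that are fixed by $\gamma$. Let $T$ be a non-separating Dehn twist.

\begin{theorem}\label{thm:twist}
For every $g\ge4$ there is an $\epsilon_g>0$ such that $M_g(\Pi)$ is of general type whenever $\fix(T,\Pi)<\epsilon_g$. In particular, $M_g(\Pi)$ is of general type for every proper normal subgroup $\Pi\subset\Mod_g$ of finite index.
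\end{theorem}

The bound on the genus is sharp, since the space of genus three curves with full level two structure is rational~\cite{DO}.

On $\rgl$ we can write the modular form down. Evaluate a basis of theta functions of even order at multiples of the torsion point, and take the determinant. On an unramified boundary component all these multiples specialize to the identity component of the degenerate Jacobian, and this makes the determinant vanish to high order.

\begin{theorem}\label{thm:explicit}
Let $g\ge4$. The space $\rgl$ is of general type in each of the following cases:
\begin{enumerate}
\item $\ell$ is prime, and $\ell\ge2^{g+1}-1$ if $g\ge5$, or $\ell\ge127$ if $g=4$;
\item $\ell$ is any integer greater than the number $\ell_g$ of Table~\ref{tab:bounds}. For $g\ge9$ this means $\ell\ge2^{g+1}-1$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not expect these bounds to be optimal, and we do not determine the list of exceptions in Theorem~\ref{thm:finite}.
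\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec:divisors} reduces the problem, for $g\ge4$, to the construction of a single modular form. In Section~\ref{sec:counting} we obtain this form by counting dimensions and prove Theorems~\ref{thm:finite} and~\ref{thm:twist}. Section~\ref{sec:theta} studies the theta determinant and proves Theorem~\ref{thm:explicit}. The analysis of automorphisms of stable curves on which Section~\ref{sec:divisors} rests is postponed to Appendix~\ref{app:age}.

\section{Divisors over a cover of the moduli space}\label{sec:divisors}

Let $g\ge3$ and $d=3g-3$, and write $\ee(x)=\exp(2\pi ix)$. Fix $X=M_g(\Pi)$ and let $\overline X$ be the normalization of $\mgbar$ in the function field of $X$. Over the locus $M_g^\circ$ of smooth curves without automorphisms, $X\to M_g$ is an \'etale cover with fiber $\Mod_g/\Pi$.

We denote by $\lambda$ and $\delta_i$ the Hodge class and the boundary divisors of the \emph{stack} of stable curves. The same symbols stand for the corresponding $\Qq$-divisors on $\mgbar$ and for their pullbacks. Put $\delta_+=\sum_{i>0}\delta_i$ and $\delta=\delta_0+\delta_+$. The class $\lambda$ is nef and big, and the canonical class of the stack is $13\lambda-2\delta$~\cite{HM}.

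\subsection{Local invariants}

A \emph{divisor over $X$} is a prime divisor $E$ on a smooth projective variety $X'$ with a birational morphism $X'\to\overline X$. Around a general point of $E$, choose a polydisc $U$ with coordinates $z,z_2,\dots,z_d$ such that $E=\{z=0\}$ and $U\setminus E$ maps to $M_g^\circ$. Let $N$ be the least integer such that the family of curves over $U\setminus E$ extends to a family of stable curves after the base change $\widetilde U\to U$ given by $z=s^N$.

Let $C$ be the central fiber. The deck transformation $s\mapsto\ee(1/N)s$ induces an automorphism $\varphi$ of $C$ of order $N$. The classifying map $f\colon\widetilde U\to B$ to the Kuranishi space of $C$ is equivariant. For a node $e$ of $C$, let $t_e$ be the coordinate on $B$ which smooths it.

\begin{notation}
Put $v_e=\frac1N\ord_s(f^*t_e)>0$. Let $v_0(E)$ and $v_+(E)$ be the sums of the $v_e$ over the non-separating and the separating nodes respectively. These are the coefficients of $E$ in $\delta_0$ and $\delta_+$. Put
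\[
A(E)=\tfrac1N\ord_s\det\bigl(f^*\Omega_B(\log\delta)\to\Omega_{\widetilde U}(\log\{s=0\})\bigr).
\]
Finally, let $\gamma_E\in\Mod_g$ be the monodromy around $E$, defined up to conjugation.
\end{notation}

We will use the following facts, which follow directly from the definitions.
\begin{itemize}
\item The number $NA(E)$ is a non-negative integer. It is positive if $C$ is smooth.
\item If $\varphi$ fixes the node $e$, then it acts on $t_e$ with eigenvalue $\ee(v_e)$.
\item We have $\gamma_E^N=\prod_eT_e^{Nv_e}$, where $T_e$ is the twist about the vanishing cycle $c_e$.
\item The divisor $E$ lies above a divisor $D$ over $M_g$, with some ramification index $k$. The invariants $A,v_0,v_+$ of $E$ are $k$ times those of $D$, and $\gamma_E$ is conjugate to $\gamma_D^k$.
\end{itemize}
We call $E$ \emph{unramified} if $D=\Delta_0$ and $k=1$.

\subsection{Modular divisors}

\begin{definition}
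A \emph{modular divisor of weight $w$} on $X$ is a $\Qq$-divisor $Z=\frac1m\divi F$, where $m>0$ is rational and $F$ is a non-zero section of a line bundle $\lambda^{\otimes mw}$ on $\overline X$. For a divisor $E$ over $X$ we put
\[
a_Z(E)=A(E)-v_0(E)-v_+(E)+\ord_EZ.
\]
\end{definition}

Since $\overline X$ is normal, it is enough to give $F$ on a birational model dominating $\overline X$. Positive rational combinations of modular divisors are again modular.

\begin{lemma}\label{lem:big}
If $X$ carries a modular divisor $Z$ of weight $w<13$ such that $a_Z(E)\ge1$ for every divisor $E$ over $X$, then $X$ is of general type.
\end{lemma}
\begin{proof}
The log canonical class of the stack is $13\lambda-\delta$. On a resolution $X'$ of $\overline X$, the definition of $A(E)$ gives
\begin{equation}\label{eq:canonical}
K_{X'}\sim_\Qq13\lambda-\delta+\sum_E(A(E)-1)E\sim_\Qq(13-w)\lambda+\sum_E(a_Z(E)-1)E.
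\end{equation}
This is the sum of a big class and an effective one.
\end{proof}

For $g\ge4$ we define
\[
s_g=6+\frac{12}{g+1}\quad\text{if $g$ is odd},\qquad s_g=\frac{6k^2+k-6}{k(k-1)}\quad\text{if $g=2k-2$}.
\]
Thus $s_4=\frac{17}2$, $s_g\le8$ for $g\ge5$, and $s_g\le\frac{36}5$ for $g\ge9$.

\begin{lemma}\label{lem:Z0}
For $g\ge4$ there is a modular divisor $Z_0$ of weight $s_g$ on $M_g$ with $Z_0\ge\delta_0+\frac72\delta_+$.
\end{lemma}
\begin{proof}
We need an effective $\Qq$-divisor of class $a\lambda-\sum b_i\delta_i$ with $a/b_0=s_g$ and $b_i\ge\frac72b_0$ for $i\ge1$. For odd $g$, the Brill--Noether divisor has $a=g+3$, $b_0=\frac{g+1}6$ and $b_i=i(g-i)$ up to a positive factor~\cite{HM,EH}. Here $b_i\ge g-1\ge4b_0$. For $g=2k-2$, the Petri divisor of~\cite[Theorem~2]{EH} has $a=6k^2+k-6$, $b_0=k(k-1)$ and $b_i\ge b_1=(2k-3)(3k-2)$ up to a positive factor. The inequality $b_1\ge\frac72b_0$ reads $(5k-4)(k-3)\ge0$.
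\end{proof}

\subsection{A criterion in genus at least four}

Only divisors with small invariants can violate the hypothesis of Lemma~\ref{lem:big}. The next statement describes them and is proved in Appendix~\ref{app:age}.

\begin{proposition}\label{prop:small}
Let $g\ge4$ and suppose that $A(E)+2v_+(E)<1$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The automorphism $\varphi$ preserves a smooth elliptic tail of $C$ and has order $3$, $4$ or $6$ on it. Moreover $A(E)\ge\frac13$, and the node $e$ of the tail has $v_e\ge\frac16$.
\item[(b)] The curve $C$ has no separating node, $A(E)\ge1-\frac1N$ and $Nv_0(E)\ge2$.
\item[(c)] The divisor $E$ is unramified, with $N=1$, $A(E)=v_+(E)=0$ and $v_0(E)=1$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:criterion}
Let $g\ge4$. Suppose that $X$ carries a modular divisor $Z_1$ of weight less than $26-3s_g$ with $\ord_EZ_1\ge1$ for every unramified $E$. Then $X$ is of general type.
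\end{corollary}
\begin{proof}
The divisor $Z=\frac32Z_0+\frac12Z_1$ has weight less than $13$, and
\[
a_Z(E)\ge A(E)+\tfrac12v_0(E)+\tfrac{17}4v_+(E)+\tfrac12\ord_EZ_1.
\]
This is at least $1$ if $A(E)+2v_+(E)\ge1$. In the three cases of Proposition~\ref{prop:small} it is at least $\frac13+\frac{17}{24}$, $(1-\frac1N)+\frac1N$ and $\frac12+\frac12$ respectively. Apply Lemma~\ref{lem:big}.
\end{proof}

\section{Covers with few unramified sheets}\label{sec:counting}

In this section we construct modular divisors by comparing the number of modular forms with the number of vanishing conditions. Counts of this kind were used by Tai~\cite{Tai}. Borisov~\cite{Bor} combined such a count with bounds for the index of a subgroup that contains many transvections, and we follow the same general plan.

\subsection{Imposing zeros}

\begin{lemma}\label{lem:count}
Fix $g\ge3$, a divisor $D$ over $M_g$, an integer $k\ge1$ and a rational number $w>0$. There is an $\epsilon>0$ with the following property. If $\fix(\gamma_D^k,\Pi)<\epsilon$, then $M_g(\Pi)$ carries a modular divisor $Z$ of weight $w$ with $\ord_EZ\ge1$ for every $E$ lying above $D$ with ramification index $k$.
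\end{lemma}
\begin{proof}
Choose a smooth projective model $Y\to\mgbar$ and a simple normal crossing divisor on $Y$, having $D$ as a component, whose complement maps isomorphically to an open subset of $M_g^\circ$. Choose positive integers $c$ and $b\ge c/w$ such that $L=c\lambda$ is Cartier on $\mgbar$. Choose $H$ on $Y$ such that $H$ and $H+D$ are very ample. None of these choices depends on $\Pi$.

Let $\pi\colon Y'\to Y$ be the normalization in the function field of $M_g(\Pi)$. By Abhyankar's lemma, $Y'$ is locally a quotient of a Kummer cover of $Y$. Hence the irreducible components of $\pi^{-1}(D)$ are disjoint. Let $P$ be the part of $\pi^*D$ supported on the components of ramification index $k$. Then $P$ is Cartier and $\mathcal{O}(P)|_P=\pi^*\mathcal{O}(D)|_P$. Moreover $\pi_*P=\nu D$, where $\nu$ is the number of sheets lying in $k$-cycles of $\gamma_D$. So $\nu\le\fix(\gamma_D^k,\Pi)\deg\pi$.

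Filtering by multiples of $P$ gives
\[
h^0(Y',m\pi^*L-mbP)\ge h^0(Y',m\pi^*L)-\sum_{j=0}^{mb-1}h^0(P,\pi^*(mL-jD)).
\]
The divisor $j(H+D)+(mb-j)H$ is base point free, so each term of the sum is at most $h^0(P,m\pi^*(L+bH))$. Now $L$ is nef and big, and $L+bH$ is ample. By asymptotic Riemann--Roch, the right hand side is therefore at least
\[
\frac{m^d}{d!}\Bigl(\deg\pi\cdot L^d-db\,\nu\,(L+bH)^{d-1}\cdot D\Bigr)+O(m^{d-1}).
\]
Take $\epsilon=L^d/\bigl(db\,(L+bH)^{d-1}\cdot D\bigr)$. If $\fix(\gamma_D^k,\Pi)<\epsilon$, then for large $m$ there is a non-zero section $F$ of $m\pi^*L$ vanishing on $mbP$. The divisor $Z=\frac w{mc}\divi F$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
The monodromy around $\Delta_0$ is $T$, and $26-3s_g\ge\frac12$. Apply Lemma~\ref{lem:count} with $D=\Delta_0$, $k=1$ and $w=\frac14$, and then Corollary~\ref{cor:criterion}. The conjugates of $T$ generate $\Mod_g$. A proper normal subgroup $\Pi$ thus contains none of them, and $\fix(T,\Pi)=0$.
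\end{proof}

\subsection{Fixed points of symplectic matrices}

We use the notation $\fix(\gamma,\Gamma)$ also for $G=\Sp_{2g}(\Zz)$. The following lemma can be deduced from the Benjamini--Schramm convergence of higher rank lattices~\cite{ABB}. We give a short proof from two classical theorems, valid for $g\ge2$. Every subgroup of finite index in $G$ is a congruence subgroup~\cite{BMS}. Every Zariski dense subgroup of $G$ has open closure in $\Sp_{2g}(\widehat\Zz)$~\cite{MVW,Wei}.

\begin{lemma}\label{lem:fix}
Let $g\ge2$, $\epsilon>0$ and $\gamma\in G\setminus\{\pm1\}$. Only finitely many subgroups $\Gamma\subset G$ of finite index satisfy $\fix(\gamma,\Gamma)\ge\epsilon$.
\end{lemma}
\begin{proof}
The finite subgroups of $G$ have bounded order. Let $V$ be an irreducible representation of $\mathbf G=\Sp_{2g}(\Cc)$ whose dimension exceeds this bound. A subgroup of $G$ which acts irreducibly on $V$ is infinite. If it also acts irreducibly on the Lie algebra of $\mathbf G$, then it is Zariski dense.

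The conjugates of $\gamma$ generate a Zariski dense subgroup. By Burnside's theorem, finitely many of them, say $k$, generate the full matrix algebra in each of these two representations. Let $\Omega\subset\mathbf G^k$ be the set of tuples $(h_i)$ for which the elements $h_i\gamma h_i^{-1}$ have this property. It is non-empty and Zariski open. Fix $m\ge\max(k,k/\epsilon)$. Since $G$ is Zariski dense, there are $h_1,\dots,h_m\in G$ all of whose subsequences of length $k$ lie in $\Omega$. Any $k$ of the elements $\gamma_i=h_i\gamma h_i^{-1}$ then generate a Zariski dense subgroup. The closures of these $\binom mk$ subgroups in $\Sp_{2g}(\widehat\Zz)$ have finite index, say at most $I$.

Suppose $\fix(\gamma,\Gamma)\ge\epsilon$. On average a coset of $\Gamma$ is fixed by at least $\epsilon m\ge k$ of the $\gamma_i$. So some conjugate of $\Gamma$ contains $k$ of them. Being a congruence subgroup, it has index at most $I$. As $G$ is finitely generated, it has only finitely many subgroups of index at most $I$.
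\end{proof}

\subsection{Genus three}

In genus three Corollary~\ref{cor:criterion} is not available, and we have to consider finitely many divisors in place of $\Delta_0$. The hyperelliptic divisor $\mathcal H$ on the stack has class $9\lambda-\delta_0-3\delta_1$~\cite{HM}. Hence $Z=\frac43(\mathcal H+\delta_0+3\delta_1)$ is a modular divisor of weight $12$, and
\[
a_Z(E)=A(E)+\tfrac13v_0(E)+3v_+(E)+\tfrac43\ord_E\mathcal H>0 .
\]

\begin{lemma}\label{lem:three}
Only finitely many divisors $D$ over $M_3$ satisfy $a_Z(D)<1$. If $E$ is a divisor over $M_3(\Pi)$ with $a_Z(E)<1$, then $\gamma_E$ does not act on homology as $\pm1$.
\end{lemma}
\begin{proof}
Take a resolution $Y$ of $\overline M_3$ on which $\Delta=\sum_D(1-a_Z(D))D$ has simple normal crossings. Comparing~\eqref{eq:canonical} on $Y$ and on higher models shows that $a_Z$ is the log discrepancy function of $(Y,\Delta)$. The coefficients of $\Delta$ are less than $1$. Such a pair has only finitely many divisors of log discrepancy less than $1$~\cite[Proposition~2.36]{KM}.

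Now suppose that $\gamma_E$ acts as $\pm1$. Then the positive multitwist $\gamma_E^N$ has finite order on homology, so all nodes of $C$ are separating. Consequently $\varphi$ acts as $\pm1$ on the Jacobian of $C$. Automorphisms of a stable curve act faithfully on its Jacobian~\cite[Theorem~1.13]{DM}, so $N\le2$. If $C$ has a node, then $3v_+(E)\ge\frac32$. If $C$ is smooth and $N=1$, then $A(E)\ge1$. If $C$ is smooth and $N=2$, then $C$ is hyperelliptic and both $A(E)$ and $\ord_E\mathcal H$ are at least $\frac12$. In each case $a_Z(E)\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

For $g\ge24$ there are no exceptions, since a finite cover of a variety of general type is of general type. It remains to treat each smaller genus separately. For $g=2$, the space $M_2(\Gamma)$ is birational to the quotient of the Siegel upper half space by $\Gamma$, and the statement is Borisov's theorem~\cite{Bor}. For $g\ge4$, apply Lemma~\ref{lem:fix} to the transvection induced by $T$ and use Theorem~\ref{thm:twist}.

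Let $g=3$ and let $Z$ be as above. Consider the pairs $(D,k)$ such that $k\,a_Z(D)<1$ and $\gamma_D^k$ does not act on homology as $\pm1$. By Lemma~\ref{lem:three} they are finite in number, say at most $r\ge1$. By the same lemma, every $E$ with $a_Z(E)<1$ lies above $D$ with ramification index $k$ for one of these pairs. Exclude finitely many $\Gamma$. Then Lemmas~\ref{lem:fix} and~\ref{lem:count} provide, for each pair, a modular divisor of weight $\frac1{2r}$ which has order at least $1$ along all such $E$. Adding these divisors to $Z$ gives a modular divisor of weight at most $\frac{25}2$ to which Lemma~\ref{lem:big} applies. \qed

\section{A determinant of theta functions}\label{sec:theta}

We now take $X=\rgl$ and denote the torsion point by $\eta$. Our goal is to replace Lemma~\ref{lem:count} by an explicit construction. It is modeled on the interpolation determinants of transcendence theory~\cite{Lau}.

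\subsection{The modular form}

Fix an even integer $n\ge2$ and put $\Sigma=\{-\frac n2+1,\dots,\frac n2\}^g$. Let $\tau$ be a period matrix and $x,y\in\Qq^g$. For $\sigma\in\Sigma$ define
\[
\vartheta_\sigma(\tau;x,y)=\sum_{m\in\Zz^g+\sigma/n}\ee\Bigl(\tfrac n2\,{}^t(m+x)\tau(m+x)+n\,{}^tm\,y\Bigr).
\]
Up to a common factor, these are the values at the point $\tau x+y$ of the standard basis of theta functions of order $n$. Changing $x$ and $y$ by integer vectors multiplies the vector $(\vartheta_\sigma)_\sigma$ by a root of unity.

We recall the theta transformation formula~\cite[\S8.6]{BL}, which for even $n$ holds for the whole symplectic group. Under a change of symplectic basis $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$, the vector $(\vartheta_\sigma)_\sigma$ is multiplied by three factors: $\det(\mathsf C\tau+\mathsf D)^{1/2}$, a unitary matrix independent of $(\tau,x,y)$, and a scalar of absolute value one independent of $\tau$.

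\begin{definition}
Let $S\subset\{0,\dots,\ell-1\}$ be a set of $n^g$ elements. For $\eta=\tau x+y$ of order $\ell$, put
\[
F_S=\det\bigl(\vartheta_\sigma(\tau;jx,jy)\bigr)_{\sigma\in\Sigma,\,j\in S}.
\]
\end{definition}

The transformation formula shows that $F_S$ is a Siegel modular form of weight $n^g/2$, with a character, for the stabilizer of $\eta$. The character has finite order, because subgroups of finite index in $\Sp_{2g}(\Zz)$ have finite abelianization~\cite{BMS}. Hence a power of $F_S$ is a section of a power of $\lambda$ on $\rgl$. The same formula shows that its orders of vanishing may be computed in any symplectic basis.

\begin{lemma}\label{lem:nonzero}
If $\ell>n+n^2+\dots+n^g$, then $F_S$ does not vanish identically on $\rgl$ for some $S$.
\end{lemma}
\begin{proof}
Diagonal period matrices are limits of period matrices of smooth curves, as one sees by smoothing a chain of elliptic curves. So it suffices to find a diagonal $\tau$ and a point of order $\ell$ for which the matrix $(\vartheta_\sigma(\tau;jx,jy))$, with $0\le j<\ell$, has rank $n^g$.

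Take $x=0$ and $y=\frac1\ell(1,n,\dots,n^{g-1})$, and let $\tau$ tend to infinity along the scalar imaginary matrices. After rescaling the rows, the entry $(\sigma,j)$ tends to $P_\sigma(\ee(j/\ell))$, where
\[
P_\sigma(u)=\prod_{i=1}^gp_{\sigma_i}\bigl(u^{n^{i-1}}\bigr),\qquad
p_k(u)=\begin{cases}u^k&\text{if }|k|<n/2,\\u^{k}+u^{-k}&\text{if }k=n/2.\end{cases}
\]
The top degrees $\sum_i\sigma_in^{i-1}$ of the Laurent polynomials $P_\sigma$ are distinct. Hence the $P_\sigma$ are linearly independent. All their exponents lie in $[-R,R]$, where $2R=n+\dots+n^g$. A non-trivial linear combination of them has at most $2R<\ell$ zeros in $\Cc^*$, so it cannot vanish at all $\ell$-th roots of unity.
\end{proof}

\subsection{Vanishing along the boundary}

Assume that $\ell>n+\dots+n^g$, fix $S$ as in Lemma~\ref{lem:nonzero}, and put
\[
\kappa=\sum_{\sigma\in\Sigma}\frac{\sigma_1^2}{2n}=n^g\,\frac{n^2+2}{24n},\qquad Z_1=\frac1\kappa\divi F_S.
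\]

\begin{proposition}\label{prop:Z1}
The divisor $Z_1$ is a modular divisor of weight $12n/(n^2+2)$. In terms of the smoothing parameter $t$ of a curve with one node, it vanishes to order
\begin{enumerate}
\item at least $1$ if the node is non-separating and the vanishing cycle is orthogonal to $\eta$, which is the case along every unramified divisor;
\item at least $4$ if $n=2$, the node cuts off an elliptic tail, and $\eta$ is trivial on the tail.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\overline X$ is normal, holomorphy can be checked at the general points of the boundary divisors. At a separating node the period matrix extends holomorphically, and so does $F_S$.

At a non-separating node, take the vanishing cycle as the first cycle of the symplectic basis. The normalized differentials then form a frame of the Hodge bundle near $t=0$. The function $\tau_{11}-\frac1{2\pi i}\log t$ and all other entries of $\tau$ are holomorphic. Writing $\|\cdot\|$ for the distance to the nearest integer, we get
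\[
\vartheta_\sigma(\tau;jx,jy)=O\bigl(|t|^{\frac n2\|\sigma_1/n+jx_1\|^2}\bigr).
\]
Thus $F_S$ is bounded, and $Z_1$ is a modular divisor of weight $n^g/(2\kappa)=12n/(n^2+2)$. The Dehn twist $\tau_{11}\mapsto\tau_{11}+1$ fixes $\eta$ exactly when $x_1\in\Zz$, that is, when $\eta$ is orthogonal to the vanishing cycle. In this case the whole row $\sigma$ is $O(|t|^{\sigma_1^2/(2n)})$. Therefore $F_S=O(|t|^\kappa)$, which proves (1).

In case (2) the matrix $\tau$ is block diagonal at $t=0$, with a first block of size one, and we may take $x_1=y_1=0$. Each entry is then the product of a factor depending only on $\sigma_1$ and a factor depending only on $(\sigma_2,\dots,\sigma_g)$ and $j$. So the matrix has rank at most $2^{g-1}$ at $t=0$. Hence $F_S$ is divisible by $t^{2^{g-1}}$, and $2^{g-1}=4\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:explicit}}

For part (2), choose $n$ as in Table~\ref{tab:bounds}. The weight of $Z_1$ is then less than $26-3s_g$, and Corollary~\ref{cor:criterion} applies.

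\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|cccccc}
$g$&$4$&$5$&$6$&$7$&$8$&$\ge9$\\\hline
$26-3s_g$&$1/2$&$2$&$5/2$&$7/2$&$73/20$&$\ge22/5$\\
$n$&$24$&$6$&$6$&$4$&$4$&$2$\\
weight of $Z_1$&$144/289$&$36/19$&$36/19$&$8/3$&$8/3$&$4$\\
$\ell_g$&$346200$&$9330$&$55986$&$21844$&$87380$&$2^{g+1}-2$
\end{tabular}
\caption{The order $n$ of the theta functions and the bound $\ell_g=n+n^2+\dots+n^g$.}
\label{tab:bounds}
\end{table}

For part (1) we take $n=2$, so that $Z_1$ has weight $4$. Put $\beta=\frac15$ if $g\ge5$ and $\beta=\frac1{10}$ if $g=4$. The divisor $Z=(1+\beta)Z_0+(1-\beta)Z_1$ has weight at most $12.8$ in the first case and $12.95$ in the second. It satisfies
\[
a_Z(E)\ge A(E)+\beta v_0(E)+\tfrac52v_+(E)+(1-\beta)\ord_EZ_1.
\]
By Lemma~\ref{lem:big}, it suffices to prove $a_Z(E)\ge1$ in the three cases of Proposition~\ref{prop:small}.

We regard $\eta$ as a class modulo $\ell$ in the homology of a nearby smooth fiber. It is fixed by $\gamma_E$. It also extends to a single-valued section over the smooth cover of $B$ obtained by extracting $\ell$-th roots of the non-separating parameters $t_e$. On that cover $F_S$ is holomorphic. Therefore, if $Z_1$ has order at least $o_e$ in $t_e$ at the general point of $\{t_e=0\}$ for each $e$, then $\ord_EZ_1\ge\sum_eo_ev_e$.

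In case (a), the homology of the tail is an orthogonal summand preserved by $\gamma_E$. On this summand $\gamma_E$ has order $3$, $4$ or $6$, so $\det(1-\gamma_E)$ is $3$, $2$ or $1$. Hence $\eta$ is trivial on the tail. Proposition~\ref{prop:Z1}(2) gives $\ord_EZ_1\ge4v_e$, and
\[
a_Z(E)\ge\tfrac13+\tfrac16\bigl(\tfrac52+4(1-\beta)\bigr)>1.
\]

In cases (b) and (c) we have $A(E)\ge1-\frac1N$, and $m=Nv_0(E)$ is a positive integer. If $m\ge1/\beta$ we are done. Otherwise $m\le4$ if $g\ge5$, and $m\le9$ if $g=4$. Let $\mathsf G$ be the dual graph of $C$ and put $m_e=Nv_e$. The map $\xi\mapsto(\langle\xi,c_e\rangle)_e$ sends the integral homology of the nearby fiber onto $H_1(\mathsf G,\Zz)$. Since $\gamma_E^N=\prod_eT_e^{m_e}$ fixes $\eta$, we have
\[
\sum_em_e\langle\eta,c_e\rangle\langle\xi,c_e\rangle\equiv0\pmod\ell\qquad\text{for all }\xi.
\]
So the image of $\eta$ lies in the kernel modulo $\ell$ of the form $\sum_em_e\xi_e\xi'_e$ on $H_1(\mathsf G,\Zz)$. By Kirchhoff's theorem, the determinant of this form is the number of spanning trees of the graph obtained by subdividing each edge $e$ into $m_e$ edges. That graph has $m$ edges. The determinant is thus positive and at most $\binom m{\lfloor m/2\rfloor}$, which is at most $6$ if $g\ge5$ and at most $126$ if $g=4$. In particular it is prime to $\ell$.

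We conclude that $\eta$ is orthogonal to every vanishing cycle. Proposition~\ref{prop:Z1}(1) now gives $\ord_EZ_1\ge v_0(E)$, and $a_Z(E)\ge A(E)+v_0(E)\ge1$. \qed

\appendix
\section{Automorphisms of small age}\label{app:age}

This appendix proves Proposition~\ref{prop:small}. We use a logarithmic form of the Reid--Shepherd-Barron--Tai criterion~\cite{Tai}. The case analysis follows the method of Harris and Mumford~\cite{HM}, except that the smoothing parameters of the nodes are accounted for separately.

\subsection{The age}

The \emph{age} of a linear map of finite order with eigenvalues $\ee(\alpha_i)$, $0\le\alpha_i<1$, is $\sum\alpha_i$. We write $\age(\varphi)$ for the age of $\varphi$ on the fiber $W$ of $\Omega_B(\log\delta)$ at $C$.

\begin{lemma}\label{lem:age}
We have $A(E)\ge\age(\varphi)$.
\end{lemma}
\begin{proof}
Choose a frame of $\Omega_B(\log\delta)$ consisting of eigenvectors $\omega_i$, with eigenvalues $\ee(\alpha_i)$. The frame $ds/s,dz_2,\dots,dz_d$ on $\widetilde U$ is invariant under the deck transformation. By equivariance, the coefficients of $f^*\omega_i$ in this frame are divisible by $s^{N\alpha_i}$.
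\end{proof}

Let $C_j$ be the components of the normalization of $C$. Let $D_j\subset C_j$ be the set of \emph{branches}, that is, of preimages of nodes. Taking residues gives an equivariant exact sequence
\[
0\to\bigoplus_jW_j\to W\to\Cc^{\{\text{nodes}\}}\to0,\qquad W_j=H^0(C_j,2K_{C_j}+D_j),
\]
where the last term is a permutation representation. Thus a cycle of $k$ nodes contributes $\frac{k-1}2$ to the age. A cycle of $k$ components contributes at least $\frac{k-1}2\dim W_j$.

We need two facts about a component $C_j$ of genus $h$ which is preserved by $\varphi$.
\begin{enumerate}
\item[(F1)] If $h\ge2$ and $\varphi$ has order at least $3$ on $C_j$, then its age on $H^0(C_j,2K_{C_j})$ is at least $1$~\cite[\S1, Proposition on p.~28]{HM}.
\item[(F2)] Suppose that $\varphi$ is a non-trivial involution on $C_j$ with quotient of genus $h'$, and that $D_j$ consists of $p$ fixed points and $q$ exchanged pairs. Then the $(-1)$-eigenspace of $W_j$ has dimension $h+h'-2+p+q$.
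\end{enumerate}
To see (F2), note that $\dim W_j=3h-3+p+2q$. The invariant part has dimension $3h'-3+r+q$, where $r=2h+2-4h'$ is the number of fixed points on $C_j$.

\subsection{Nodes and components}

\begin{lemma}\label{lem:components}
Let $g\ge4$ and $\age(\varphi)<1$.
\begin{enumerate}
\item If $\varphi$ moves a component $C_j$, then it moves a node, and $\varphi^2$ is the identity on $C_j$.
\item If $\varphi^2$ is not the identity on $C_j$, then $C_j$ has genus one. Either $C_j$ is an elliptic tail on which $\varphi$ has order $3$, $4$ or $6$, and it contributes at least $\frac13$ to the age. Or $\varphi$ has order $4$ on $C_j$, and it contributes at least $\frac34$.
\end{enumerate}
\end{lemma}
\begin{proof}
The permutation of the nodes is either trivial or a transposition, and a transposition contributes $\frac12$. Hence the orbits of branches have length $1$, $2$ or $4$. An orbit of length $4$ can only consist of the four branches of two exchanged nodes.

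(1) We have $\dim W_j\le1$, and so $\#D_j\le4$. A fixed node on $C_j$ has its branches exchanged, so it joins $C_j$ to $\varphi(C_j)$. If all nodes on $C_j$ were fixed, then $C$ would be the union of these two components. This would give $3g-3=2\dim W_j+\#D_j\le6$, which is false.

Hence a node is moved. It follows that $\dim W_j=0$, so $C_j$ is rational with three branches. If $\varphi^2$ is not the identity on $C_j$, then one of these branches has an orbit of length $4$. In that case every node meeting the orbit of $C_j$ has both of its branches on this orbit. So $C$ consists of at most four rational components with three branches each, and $2g-2\le4$. This is again false.

(2) By (1), $\varphi$ preserves $C_j$. Let $k\ge3$ be its order there. By (F1) the genus of $C_j$ is at most one.

Suppose that $C_j$ is rational. One of its three or more branches is not fixed, so it has an orbit of length $k$. Therefore $k=4$ and two nodes are exchanged. In a suitable coordinate $W_j$ contains $du^2/(u^4-1)$, which has eigenvalue $-1$. The total age is then at least $1$, a contradiction.

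So $C_j$ has genus one. Let $\varphi$ act on the holomorphic differential by $\ee(\alpha)$. Up to a twist by this character, $W_j$ is $H^0(K_{C_j}+D_j)$. Its eigenvalues are therefore $\ee(2\alpha)$ together with the numbers $\ee(\alpha)\zeta$, where $\zeta$ runs over the eigenvalues of $\varphi$ on the sum-zero subspace of $\Cc^{D_j}$. If $\varphi$ were a translation, there would be an orbit of length $4$, contributing $\frac32$. Hence $\ee(\alpha)$ has order $k\in\{3,4,6\}$, and $\ee(2\alpha)$ contributes at least $\frac13$. If $\#D_j=1$, then $C_j$ is an elliptic tail.

Assume $\#D_j\ge2$. If $k=3$, then all branches are fixed and $\zeta=1$ occurs. If $k=6$, then $\varphi$ has only one fixed point, so there is an orbit of length $2$ and $\zeta=-1$ occurs. In both cases $\ee(2\alpha)$ and $\ee(\alpha)\zeta$ are the two primitive cube roots of unity, which together contribute $1$. So $k=4$. Then $\zeta=1$ or $\zeta=-1$ occurs, and the contribution is at least $\frac12+\frac14$.
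\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

By Lemma~\ref{lem:age} we have $\age(\varphi)<1$. We distinguish three cases according to the order of $\varphi$.

Suppose $N=1$. All invariants are integers, so $A(E)=v_+(E)=0$, and $C$ is singular. If $v_0(E)\ge2$ we are in case (b). Otherwise $C$ has a single node, with $v_e=1$. Since $A(E)=0$, the map $f$ is then \'etale, and we are in case (c).

Suppose $N=2$. A separating node would give $2v_+(E)\ge1$, so there is none. By (F2), an involution of a smooth curve has age at least $\frac{g-2}2\ge1$, so $C$ is singular. If $C$ has only one node, then it is irreducible, and $\varphi$ either exchanges the two branches or acts by $-1$ on both. It then acts trivially on $t_e$, and $v_e$ is an integer. Whatever the number of nodes, we get $2v_0(E)\ge2$.

To be in case (b) it remains to show that $\age(\varphi)\ne0$. If the age is zero, then $\varphi$ fixes all nodes and, by Lemma~\ref{lem:components}(1), preserves all components. Take a component on which it is non-trivial. By (F2) we have $h+h'+p+q=2$, and each of the $q$ exchanged pairs forms a node. If $p=2$, the component is unstable. If $p=1$, then $C$ has a separating node. If $p=0$, then $C$ is irreducible of genus $h+q\le2$. All three are impossible.

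Finally, suppose $N\ge3$, and consider the components on which $\varphi^2$ is not the identity. They are described in Lemma~\ref{lem:components}(2). Assume first that one of them is not an elliptic tail. It is then the only one, because $\frac34+\frac13>1$. So $N=4$ and $A(E)\ge\frac34$. A separating node would give $2v_+(E)\ge\frac12$, so there is none. Since $C$ has a component of geometric genus one and $g\ge4$, it has at least two nodes. Hence $4v_0(E)\ge2$, and we are in case (b).

Otherwise all these components are elliptic tails. Pick one and let $e$ be its node. The component on the other side of $e$ is not an elliptic tail, so $\varphi$ acts on its branch at $e$ by $\pm1$. The eigenvalue $\ee(v_e)$ on $t_e$ is the product of the eigenvalues on the two branches, and thus has order $3$, $4$ or $6$. Therefore $v_e\ge\frac16$. The tail contributes at least $\frac13$ to the age, and we are in case (a). \qed

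\end{document}
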